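\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathtools,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\K{{\mathbf K}}
\newcommand\ind{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\newcommand\pp{{\mathsf p}}
\newcommand\qq{{\mathsf q}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Caustics and Berry's variance law]{On caustics and the failure of Berry's variance law on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berry's planar model predicts logarithmic variances, with universal constants, for the nodal length and for the number of dislocation points of high energy waves. We show that these constants are not universal for monochromatic random waves on a closed surface. Caustics contribute at the leading order, and both constants get multiplied by an explicit sum over the zeros of the Jacobi fields. For a generic metric and a smooth spectral window this gives the exact asymptotic variance. For the window $[\lambda,\lambda+1]$ on a surface without self-focal points it gives a lower bound, which exceeds Berry's value exactly when there are conjugate points. The examples include generic spheres and tori, as well as a real analytic sphere with Bernoulli geodesic flow.
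\end{abstract}

\maketitle

\noindent
{\bf AMS classification:} 60G60; 60G15, 58J40, 58J50, 53C22.\\
{\bf Keywords:} Random waves, nodal statistics, Wiener chaos, caustics, conjugate points.

\section{Introduction}

Berry \cite{Be02} used the isotropic Gaussian solution of the planar Helmholtz equation to predict the nodal statistics of chaotic systems. At frequency $\lambda$, he found a variance $\frac1{256\pi}\log\lambda$ per unit area for the nodal length, and a variance $\frac{11}{64\pi^3}\lambda^2\log\lambda$ per unit area for the number of dislocation points, {\em i.e.} the zeros of a complex wave. Both formulas were proved for the planar model by Nourdin, Peccati and Rossi \cite{NPR}. On the round sphere, Wigman \cite{W10} obtained a logarithmic variance for the nodal length.

On a general surface the eigenvalues are simple, and one works with Zelditch's monochromatic random waves \cite{Ze09}. These are Gaussian combinations of the eigenfunctions whose frequencies lie in $[\lambda,\lambda+1]$. Around a point which is not self-focal they converge to the planar model \cite{CH20}. One is thus led to ask whether Berry's formulas hold for them on a generic surface, or at least on a chaotic one; see \cite{W22} for a survey. Canzani and Hanin \cite{CH20} bounded the variance of the nodal length by $O(\lambda^{3/2})$ under a non-focality assumption. In the absence of conjugate points, Dierickx, Nourdin, Peccati and Rossi \cite{DNPR} recovered Berry's constant on balls of radius $o(\lambda^{-1}(\log\lambda)^{1/25})$. Under the same assumption, Stecconi and Todino \cite{ST26} recently proved the bound $O(\lambda/\log\lambda)$ on the whole surface, and left the true order as an open problem.

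Our starting point is the method of Dalmao, Estrade and Le\'on \cite{DEL} for dislocation lines in $\R^3$, which builds on \cite{KL01,MPRW,NPR}. One expands the nodal measure into Wiener chaoses, checks that the second one cancels for monochromatic waves, and reads the size of the others from the integrability of the powers of the covariance. On a surface the fourth power is the critical one. Along a geodesic issued from $x$, the covariance has size $(\lambda|j(t)|)^{-1/2}$ and the area element is $|j(t)|\,dt\,d\theta$, where $j$ is the Jacobi field vanishing at $x$. The fourth moment thus involves $\int dt/|j(t)|$. Berry's logarithm is the divergence of this integral at $t=0$, but the integral diverges at every conjugate point too. In optics, the logarithmic growth of fourth moments at caustics has long been known, see \cite{Be77}.
\\

We turn this observation into an exact formula, without any assumption on the type of the caustics. Every zero $t$ of $j$ contributes with the weight $1/|j'(t)|$, damped by the Fourier transform of the spectral window. For smooth windows we deduce the asymptotic variance of both nodal statistics for a generic metric on any closed surface. For Zelditch's window we deduce that the answer to the above question is negative, for generic metrics on the sphere and on the torus as well as for some chaotic ones. The main analytic step extracts an exact constant from the argument of Carleson and Sj\"olin \cite{CS72}, in the form given by H\"ormander \cite{Ho73}.
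\\

Section \ref{sec:model} introduces the waves and states Theorem \ref{TheoVar} and Corollary \ref{cor:fail}. Section \ref{sec:cov} computes the fourth moment of the covariance function. The chaotic decomposition is the subject of Section \ref{sec:H}. In Section \ref{sec:var} we complete the proofs and work out two examples.

\section{Model and main results}\label{sec:model}

Let $(M,g)$ be a smooth, closed, connected surface, and let $(\varphi_n)$ be a real orthonormal basis of $L^2(M)$ with $-\Delta\varphi_n=\lambda_n^2\varphi_n$, $\lambda_n\ge0$. We write $\widehat h(t)=\int e^{-its}h(s)ds$, and we call $h$ {\em band-limited} if it is a real Schwartz function and $\widehat h$ has compact support. A {\em window} is a fixed function $w\ge0$ with $\int w=1$ which is either
\begin{itemize}
\item {\em sharp}: $w=\eta^{-1}\ind_{[0,\eta]}$ for some $\eta>0$; or
\item {\em smooth}: $w$ is band-limited.
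\end{itemize}
Given independent standard Gaussian variables $\xi_n$, the monochromatic random wave is
\[
f_\lambda(x)=\sqrt{\frac{2\pi}{\lambda}}\ \sum_n\sqrt{w(\lambda_n-\lambda)}\ \xi_n\,\varphi_n(x),\quad x\in M.
\]
Zelditch's model corresponds to the sharp window with $\eta=1$. Let $\tilde f_\lambda$ be an independent copy of $f_\lambda$. We study
\[
Z_1={\rm length}\{f_\lambda=0\},\qquad Z_2=\#\{f_\lambda+i\tilde f_\lambda=0\}
\]
as $\lambda\to\infty$, and we denote by $Z_k[q]$ the projection of $Z_k$ on the $q$-th Wiener chaos. In this setting Berry's law reads
\begin{equation}\label{e:berry}
\Var(Z_k)\sim B_k\area(M)\,\lambda^{2k-2}\log\lambda,\qquad B_1=\frac1{256\pi},\quad B_2=\frac{11}{64\pi^3}.
\end{equation}

We need some geometric notation. For a unit vector $\theta\in S_xM$, let $\gamma_\theta(t)=\exp_x(t\theta)$ and let $j_\theta$ solve
\[
j''+\kappa(\gamma_\theta(t))\,j=0,\qquad j(0)=0,\quad j'(0)=1,
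\]
where $\kappa$ is the Gauss curvature. The zeros of $j_\theta$ other than $0$ are the conjugate times. With $d\theta$ the arc length on $S_xM$, we define a measure $\nu$ on $\R$ and a number $I(w)$ by
\[
\nu(B)=\frac1{2\pi}\int_M\int_{S_xM}\ \sum_{t\in B,\ j_\theta(t)=0}\frac1{|j_\theta'(t)|}\,d\theta\,dx,
\qquad I(w)=\int_\R|\widehat w|^4\,d\nu .
\]
The atom of $\nu$ at $0$ contributes exactly $\area(M)$ to $I(w)$.

A point $x$ is {\em self-focal} if the set of $\theta\in S_xM$ such that $\gamma_\theta$ returns to $x$ has positive measure. The metric is {\em bumpy} if $1$ is not an eigenvalue of the linearized Poincar\'e map of any closed geodesic, iterates included. In the $C^\infty$ topology, a residual set of metrics have no self-focal point \cite[Lemma 6.1]{SZ02} and are bumpy \cite{An82}.

\begin{theorem}\label{TheoVar}
Assume that $M$ has no self-focal point. Let $w$ be a window and $k\in\{1,2\}$. Then $I(w)<\infty$ and, as $\lambda\to\infty$,
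\begin{enumerate}
\item[(i)] $\displaystyle \Var(Z_k)=\Var(Z_k[2])+\big(B_k\,I(w)+o(1)\big)\lambda^{2k-2}\log\lambda$;
\item[(ii)] if moreover $w$ is smooth and $g$ is bumpy, then $\Var(Z_k[2])=O(\lambda^{2k-2})$, so that
\[
\Var(Z_k)\sim B_k\,I(w)\,\lambda^{2k-2}\log\lambda .
\]
\end{enumerate}
\end{theorem}

The next statement compares this with \eqref{e:berry}.

\begin{corollary}\label{cor:fail}
Let $w$ be a sharp window, of any width.
\begin{enumerate}
\item[(i)] Assume that $M$ has no self-focal point. Then $I(w)=\area(M)$ if and only if $M$ has no conjugate points. If it has some, then
\begin{equation}\label{e:fail}
\liminf_{\lambda\to\infty}\frac{\Var(Z_k)}{\lambda^{2k-2}\log\lambda}>B_k\area(M),\quad k=1,2.
\end{equation}
\item[(ii)] Inequality \eqref{e:fail} holds for a residual set of metrics on the sphere, the projective plane, the torus and the Klein bottle.
\item[(iii)] It also holds for some real analytic metric on the sphere whose geodesic flow is Bernoulli.
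\end{enumerate}
\end{corollary}

Both results are proved in Section \ref{sec:var}. We will see there that $I(w)/\area(M)$ can be arbitrarily large.

\begin{remark}
For sharp windows we do not determine the order of $\Var(Z_k[2])$. Our bound for it depends on the remainder in the pointwise Weyl law, see Lemma \ref{l:I2}. Corollary \ref{cor:fail} only uses that this term is non-negative. We also stress that our results concern the Gaussian ensembles, not the individual eigenfunctions which motivated \cite{Be02}.
\end{remark}

\section{Fourth moment of the covariance function}\label{sec:cov}

Let $E_x=\R\oplus T_xM$ and $Du=(u,\sqrt2\,\nabla u/\lambda)$. For a unit vector $v\in T_xM$ we put $e_v=(1,i\sqrt2\,v)$, and we extend multilinear forms complex linearly. For bounded and rapidly decreasing $h$, set
\[
\K_h(x,y)=\frac{2\pi}\lambda\sum_nh(\lambda_n-\lambda)\,D\varphi_n(x)\otimes D\varphi_n(y)\ \in E_x\otimes E_y .
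\]
Thus $\K=\K_w$ is the covariance function of $Df_\lambda$. We write $\Sigma_x=\K(x,x)$, and $|\cdot|$ is the Euclidean norm of tensors. The letter $C$ stands for constants independent of $\lambda$. The goal of this section is the following result.

\begin{proposition}\label{p:four}
Assume that $M$ has no self-focal point. Let $P$ be a homogeneous quartic polynomial on $E_x\otimes E_y$, depending smoothly on $(x,y)$. Suppose that
\[
\overline P=\frac1{2\pi}\int_0^{2\pi}P\big({\rm Re}(e^{is}\,\bar e_v\otimes e_{v'})\big)\,ds
\]
does not depend on $x,y$ or on the unit vectors $v\in T_xM$, $v'\in T_yM$. Then
\[
\lim_{\lambda\to\infty}\frac{\lambda^2}{\log\lambda}\int_{M\times M}P(\K)=\frac{8\overline P}{\pi}\,I(w).
\]
Moreover $\int_{M\times M}|\K|^6\le C\lambda^{-2}$.
\end{proposition}

The assumption on $P$ holds whenever $P$ is the same polynomial in all orthonormal frames of $T_xM$ and $T_yM$, for instance for $P=|\cdot|^4$.

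\subsection{Oscillatory integrals}
Fix $x$ and let $\Lambda=\R\times S_xM$. The map $\iota(t,\theta)=\dot\gamma_\theta(t)$ is a Lagrangian immersion of $\Lambda$ in $TM\simeq T^*M$. For $z=(t,\theta)$ we write $-z=(-t,-\theta)$, so that $\iota(-z)=-\iota(z)$.

We cover $\Lambda$ with {\em charts} built as follows. Given $(t_0,\theta_0)$, and $\theta$ close to $\theta_0$, consider the short arc through $x$ which is orthogonal to $\theta$ and has a given constant geodesic curvature. The geodesics normal to this arc define a solution $\varrho$ of the Jacobi equation along $\gamma_\theta$, with $\varrho(0)=1$ and with $\varrho'(0)$ prescribed by the curvature of the arc. Independent solutions have no common zero, so we can choose this curvature in such a way that $\varrho(t_0)\ne0$. The normal geodesics then foliate a neighbourhood of $\gamma_{\theta_0}(t_0)$. Let $\Phi(y,\theta)$ be the time, close to $t_0$, at which one of them passes through $y$. We have $|\nabla\Phi|=1$, where $\nabla$ acts on $y$.

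By the first variation formula, $\partial_\theta\Phi=s+O(s^2)$, where $s$ is the arc length from $x$ to the foot of the normal geodesic through $y$. Hence, in a small enough chart, $\nabla\partial_\theta\Phi\neq0$, and $\partial_\theta\Phi$ vanishes exactly at the points $(\gamma_\theta(t),\theta)$ with $t$ close to $t_0$. At these points
\begin{equation}\label{e:phase}
\Phi=t,\qquad \nabla\Phi=\iota(t,\theta),\qquad |\nabla\partial_\theta\Phi|=\frac1{|\varrho(t)|},\qquad \partial_\theta^2\Phi=-\frac{j_\theta(t)}{\varrho(t)} .
\end{equation}
The last identity is obtained by differentiating $\partial_\theta\Phi(\gamma_\theta(t),\theta)=0$ with respect to $\theta$. The Wronskian $\varrho j_\theta'-\varrho'j_\theta$ equals $1$, so that
\begin{equation}\label{e:wr}
\varrho(t)=1/j_\theta'(t)\quad\mbox{whenever } j_\theta(t)=0 .
\end{equation}

To a smooth function $b$ on $\Lambda$, compactly supported in a chart, we attach the function
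\begin{equation}\label{e:ub}
u[b](y)=\frac1{2\pi}\int e^{i\lambda\Phi(y,\theta)}a(y,\theta)\,d\theta,\qquad
a(\gamma_\theta(t),\theta)=\omega\,|\varrho(t)|^{-1/2}\,b(t,\theta).
\end{equation}
Here $a$ is any smooth compactly supported amplitude with the indicated restriction. The constant $\omega$ is the Maslov factor of the chart; it has modulus one, and it equals $1$ when $t_0=0$. The condition on $a$ says that the principal symbol of $u[b]$ is $b\,|dt\,d\theta|^{1/2}$. We shall use two classical facts.
\begin{enumerate}
\item[(F1)] Up to an error $O(1/\lambda)$ in the uniform norm, $u[b]$ depends neither on the choice of $a$ nor on the chart. A partition of unity thus defines $u[b]$ for all $b\in C_c^\infty(\Lambda)$. With the same error, $\overline{u[b]}=u[b^*]$, where $b^*(z)=\overline{b(-z)}$.
\item[(F2)] If $h$ is band-limited then, componentwise and uniformly in $(x,y)$,
\[
\K_h(x,\cdot)=u\big[\,\widehat h(-t)\ \bar e_\theta\otimes e_{\iota(t,\theta)}\big]+O(1/\lambda).
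\]
Locally in $x$, the phases and amplitudes can be taken smooth in $x$.
\end{enumerate}
Fact (F1) is the invariance of the principal symbol of an oscillatory function \cite[Section 1]{Du74}. For (F2), one writes
\[
h(\sqrt{-\Delta}-\lambda)=\frac1{2\pi}\int\widehat h(-t)\,e^{i\lambda t}e^{-it\sqrt{-\Delta}}\,dt .
\]
The wave group is a Fourier integral operator associated with the geodesic flow, and its principal symbol is invariant under the flow \cite[Section 1]{DG75}. Stationary phase in $t$ and in the radial frequency variable gives (F2). The normalization is read at $t=0$, where the leading term is the Euclidean one, and the two operators $D$ multiply the symbol by $\bar e_\theta$ and $e_{\iota(t,\theta)}$.

We also need H\"ormander's estimate \cite{Ho73}. Let $\Psi(y,X)$ be real and smooth on $\R^m\times\R^m$, with $\det\Psi''_{yX}\ne0$ on the support of $\alpha\in C_c^\infty$. Then
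\begin{equation}\label{e:hor}
T_\alpha F(y)=\int e^{i\lambda\Psi(y,X)}\alpha(y,X)F(X)\,dX\quad\mbox{satisfies}\quad\|T_\alpha F\|_2\le C\lambda^{-m/2}\|F\|_2 .
\end{equation}
The constant is locally uniform in smooth parameters. Applying the case $m=1$ with one coordinate of $y\in\R^2$ frozen, we get
\begin{equation}\label{e:hor1}
\Big\|\int e^{i\lambda\psi(y,\theta)}a(y,\theta)\,d\theta\Big\|_{L^2(dy)}\le C\lambda^{-1/2}\quad\mbox{if }\nabla\partial_\theta\psi\ne0\mbox{ on the support of }a .
\end{equation}

\subsection{Contribution of the caustics}
Let $\varpi$ be the measure on $\Lambda$ given by
\[
\int F\,d\varpi=\int_{S_xM}\ \sum_{t:\,j_\theta(t)=0}\frac{F(t,\theta)}{|j_\theta'(t)|}\,d\theta .
\]

\begin{lemma}\label{l:loc}
Let $b_1,\dots,b_4$ be supported in the same, sufficiently small, chart. Then
\begin{equation}\label{e:L46}
\|u[b_1]\|_4^4\le C\lambda^{-2}\log\lambda,\qquad\|u[b_1]\|_6^6\le C\lambda^{-2},
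\end{equation}
locally uniformly in $x$, and
\[
\lim_{\lambda\to\infty}\frac{\lambda^2}{\log\lambda}\int_Mu[b_1]\,u[b_2]\,\overline{u[b_3]}\,\overline{u[b_4]}\,dy=\frac1{2\pi^2}\int b_1b_2\bar b_3\bar b_4\,d\varpi .
\]
\end{lemma}

\begin{proof}
Put $u_i=2\pi u[b_i]$ and let $a_i$ be its amplitude.
\medskip

\noindent{\bf Step 1:} As in \cite{CS72,Ho73}, we write the two integration variables in the product $u_1u_2$ as $\vartheta\pm s$, and we set $p=s^2$ and $X=(\vartheta,p)$. The functions
\begin{align*}
\Psi(y,X)&=\Phi(y,\vartheta+s)+\Phi(y,\vartheta-s),\\
\alpha(y,X)&=a_1(y,\vartheta+s)\,a_2(y,\vartheta-s)+a_1(y,\vartheta-s)\,a_2(y,\vartheta+s)
\end{align*}
are even in $s$. By Whitney's theorem they are smooth in $p$ and extend smoothly to small negative $p$. We define $\alpha'$ from $a_3,a_4$ in the same way. Let $\chi(X)$ be a cutoff equal to $1$ on the supports of $\alpha$ and $\alpha'$, and let $F=\chi\,p^{-1/2}\ind_{p>0}$. Then
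\[
u_1u_2=T_\alpha F,\qquad u_3u_4=T_{\alpha'}F .
\]
At $p=0$ we have $\partial_X\Psi=(2\partial_\theta\Phi,\partial_\theta^2\Phi)$. Since $|\nabla\Phi|=1$, the vector $\nabla\partial_\theta\Phi$ is orthogonal to $\nabla\Phi$, and $\langle\nabla\partial_\theta^2\Phi,\nabla\Phi\rangle=-|\nabla\partial_\theta\Phi|^2$. Hence, in an orthonormal frame,
\begin{equation}\label{e:det}
|\det\Psi''_{yX}|=2\,|\nabla\partial_\theta\Phi|^3\neq0\quad\mbox{at }p=0 .
\end{equation}
So \eqref{e:hor} applies with $m=2$ if the chart is small. Interpolation with the trivial $L^1\to L^\infty$ bound gives $\|T_\alpha F\|_3\le C\lambda^{-2/3}\|F\|_{3/2}$. Since $F\in L^{3/2}$, the choice $b_2=b_1$ yields the second bound in \eqref{e:L46}.
\medskip

\noindent{\bf Step 2:} The function $F$ just fails to be in $L^2$. Let $F_\lambda(X)=\beta(\lambda p)F(X)$, where $\beta$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. We apply \eqref{e:hor1} in the variable $\vartheta$ for each $p$, and then Minkowski's inequality:
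\begin{equation}\label{e:trunc}
\|T_\alpha(F-F_\lambda)\|_2\le C\lambda^{-1/2}\int_0^{2/\lambda}p^{-1/2}dp\le C\lambda^{-1}.
\end{equation}
A direct computation gives
\begin{equation}\label{e:Fl}
\|F_\lambda\|_2^2\le C\log\lambda,\qquad\|\lambda^{-1}\partial_XF_\lambda\|_2\le C .
\end{equation}
The first bound in \eqref{e:L46} follows from \eqref{e:hor}, \eqref{e:trunc} and \eqref{e:Fl}.
\medskip

\noindent{\bf Step 3:} In the kernel of $T_{\alpha'}^*T_\alpha$, write $\Psi(y,X')-\Psi(y,X)=\langle X-X',\Xi\rangle$, where $\Xi$ is the mean of $-\partial_X\Psi(y,\cdot)$ over the segment $[X,X']$. By \eqref{e:det}, $y\mapsto\Xi$ is a change of variables in a small chart. The semiclassical calculus \cite[Chapter 4]{Zw} then gives
\[
T_{\alpha'}^*T_\alpha=\Big(\frac{2\pi}\lambda\Big)^2\Big(\sigma\big(X,(i\lambda)^{-1}\partial_X\big)+O_{L^2\to L^2}(\lambda^{-1})\Big),
\]
where $\sigma\in C_c^\infty(\R^4)$ is defined by
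\[
\sigma\big(X,-\partial_X\Psi(y,X)\big)=\frac{\alpha\,\overline{\alpha'}}{|\det\Psi''_{yX}|}(y,X)
\]
and vanishes at the other points. Write $\sigma(X,\Xi)=\sigma(X,0)+\sum_i\sigma_i(X,\Xi)\,\Xi_i$. The symbols $\sigma_i$ are bounded together with their derivatives, so they define uniformly bounded operators on $L^2$. By \eqref{e:Fl},
\[
\sigma\big(X,(i\lambda)^{-1}\partial_X\big)F_\lambda=\sigma(X,0)F_\lambda+O_{L^2}(1).
\]
Together with \eqref{e:trunc}, this shows that
\begin{align*}
\lambda^2\int u_1u_2\bar u_3\bar u_4\,dy&=4\pi^2\int\sigma(X,0)F_\lambda(X)^2\,dX+O(\sqrt{\log\lambda})\\
&=4\pi^2\log\lambda\int\sigma\big((\vartheta,0),0\big)\,d\vartheta+O(\sqrt{\log\lambda}).
\end{align*}
The last integrand is evaluated at the point $y$, if any, where $\partial_\theta\Phi=\partial^2_\theta\Phi=0$. By \eqref{e:phase} this means $y=\gamma_\vartheta(t)$ with $j_\vartheta(t)=0$. By \eqref{e:ub}, \eqref{e:det} and \eqref{e:wr}, its value is
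\[
\frac{4\,|\varrho|^{-2}\,b_1b_2\bar b_3\bar b_4}{2\,|\varrho|^{-3}}=\frac{2\,b_1b_2\bar b_3\bar b_4}{|j_\vartheta'(t)|}.
\]
Dividing by $(2\pi)^4$ ends the proof.
\end{proof}

By a partition of unity, \eqref{e:L46} holds for all $b_1\in C_c^\infty(\Lambda)$. We now check that different sheets of $\Lambda$ do not interact.

\begin{lemma}\label{l:glob}
If $x$ is not self-focal and $b_1,\dots,b_4\in C_c^\infty(\Lambda)$, then
\begin{equation}\label{e:glob}
\lim_{\lambda\to\infty}\frac{\lambda^2}{\log\lambda}\int_M\prod_{i=1}^4u[b_i]\,dy=\frac1{2\pi^2}\sum_{i=2}^4\int b_1(z)\,b_i(z)\prod_{l\ne1,i}b_l(-z)\,d\varpi(z).
\end{equation}
\end{lemma}

\begin{proof}
Let the $b_i$ be supported in $\{|t|\le T\}$. The set of $\theta$ such that $\gamma_\theta(t)=x$ for some $0<|t|\le2T$ is compact, symmetric and negligible. Take an even cutoff $0\le\chi(\theta)\le1$ equal to $1$ near this set. Lemma \ref{l:loc}, applied in a fixed finite family of charts, gives
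\[
\limsup_{\lambda\to\infty}\frac{\lambda^2}{\log\lambda}\,\|u[\chi b_i]\|_4^4\le C\int\chi\,d\theta ,
\]
with $C$ independent of $\chi$. By H\"older's inequality, replacing each $b_i$ by $(1-\chi)b_i$ changes both sides of \eqref{e:glob} by an arbitrarily small amount. We may therefore assume that the $b_i$ are supported in a compact set $\Lambda'=-\Lambda'$ on which $\iota$ is injective.

Let $[v]$ denote the class of $v$ in the projectivized tangent bundle. Fix a small $\eps>0$, so that every ball of radius $2\eps$ centered in $\Lambda'$ lies in a chart as in Lemma \ref{l:loc}. By compactness there is $\delta\in(0,\eps)$ such that, for $z,z'\in\Lambda'$, either $z'$ is within $\eps$ of $z$ or $-z$, or $[\iota(z)]$ and $[\iota(z')]$ are at distance at least $\delta$. By multilinearity we may assume that each $b_i$ is supported within $\eps$ of a point $z_i\in\Lambda'$, and that $\nabla\Phi_i$ stays within $\delta/3$ of $\iota(z_i)$ on the support of the amplitude of $u[b_i]$. There are three cases.

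Suppose first that some $z_i$ is not within $\eps$ of $\pm z_1$. Then $\nabla\Phi_1(y,\theta)$ and $\nabla\Phi_i(y,\theta')$ are never parallel on the supports, and neither are the non-zero vectors $\nabla\partial_\theta\Phi_1$ and $\nabla\partial_{\theta'}\Phi_i$ orthogonal to them. So \eqref{e:hor} applies to the phase $\Phi_1(y,\theta)+\Phi_i(y,\theta')$ and gives $\|u[b_1]u[b_i]\|_2\le C/\lambda$. By \eqref{e:L46} the integral in \eqref{e:glob} is $O(\lambda^{-2}\sqrt{\log\lambda})$. The right-hand side vanishes because of the supports.

In the other cases each $z_i$ is within $\eps$ of $s_iz_1$, for some signs $s_i$ with $s_1=1$. If $\sum s_i\neq0$, the gradient of $\sum\Phi_i$ in $y$ has norm at least $1$. The integral is then rapidly decreasing in $\lambda$, and the right-hand side vanishes again.

Finally, if $\sum s_i=0$, say $s_3=s_4=-1$, we write $u[b_3]u[b_4]$ as $\overline{u[b_3^*]}\,\overline{u[b_4^*]}$ by (F1). The symbols $b_1,b_2,b_3^*,b_4^*$ are supported in one chart, and Lemma \ref{l:loc} gives the only non-zero term of the right-hand side.
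\end{proof}

\subsection{From smooth to sharp windows}
The weights $1/|j'_\theta(t)|$ may be exponentially large in $t$, but they are bounded on average.

\begin{lemma}\label{l:nu}
For all $a\in\R$ we have $\nu([a,a+1])\le C\area(M)$, where $C$ only depends on an upper bound for $\kappa$. In particular $I(w)<\infty$.
\end{lemma}

\begin{proof}
Along a given geodesic, let $y_1,y_2$ solve the Jacobi equation with $y_1y_2'-y_2y_1'=1$, and put $J(s,s')=y_1(s)y_2(s')-y_2(s)y_1(s')$. Then $J(s,\cdot)$ is the solution vanishing at $s$ with derivative $1$. At a zero of $J$ we have $(y_1,y_2)(s')=c\,(y_1,y_2)(s)$ for some $c\ne0$, whence $\partial_sJ=-c$ and $\partial_{s'}J=1/c$. The zero set is thus a union of graphs with slope $ds'/ds=c^2$.

By invariance of the Liouville measure, $\nu([a,a+1])/\area(M)$ is at most the mean, over all geodesics, of
\[
\int_0^1\sum_{s'\in[a,a+2],\ J(s,s')=0}|c|\ ds .
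\]
We use $|c|\le1+c^2$. The first term counts the zeros of $J$ on the vertical sections of $[0,1]\times[a,a+2]$. After a change of variables, the second one counts them on the horizontal sections. Both counts are bounded by Sturm's comparison theorem. The last claim follows from $|\widehat w(t)|\le C/(1+|t|)$.
\end{proof}

The next lemma is a version of the Hardy-Littlewood majorant property of even exponents.

\begin{lemma}\label{l:maj}
If $|h|\le H$ and $q$ is an even integer, then $\|\K_h\|_{L^q(M\times M)}\le C\|\K_H\|_{L^q(M\times M)}$, where $C$ only depends on $q$ and $M$.
\end{lemma}

\begin{proof}
Choose finitely many vector fields $V_i$ with $\sum(V_iu)^2=|\nabla u|^2$ for all $u$. Put $D_0u=u$ and $D_iu=\sqrt2\,V_iu/\lambda$. Let $K_h^{il}$ be defined as $\K_h$, with $D_i$ acting in $x$ and $D_l$ in $y$, so that $|\K_h|^2=\sum_{i,l}(K_h^{il})^2$. For ${\mathbf n}=(n_1,\dots,n_q)$ set $A^i_{\mathbf n}=\int_M\prod_rD_i\varphi_{n_r}$. Then
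\[
\int_{M\times M}(K_h^{il})^q=\Big(\frac{2\pi}\lambda\Big)^q\sum_{\mathbf n}A^i_{\mathbf n}A^l_{\mathbf n}\prod_rh(\lambda_{n_r}-\lambda).
\]
By the Cauchy-Schwarz inequality this is at most $\big(\int(K_H^{ii})^q\int(K_H^{ll})^q\big)^{1/2}$.
\end{proof}

If $w$ is sharp and $T\ge1$, there exist band-limited functions $h_T,H_T$ such that
\begin{equation}\label{e:approx}
|w-h_T|\le H_T,\qquad|\widehat H_T|\le\frac CT\,\ind_{[-T,T]},\qquad|\widehat h_T|\le|\widehat w|,\qquad\widehat h_T\underset{T\to\infty}{\longrightarrow}\widehat w .
\end{equation}
Indeed, take a Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\widehat\phi$ supported in $[-1,1]$, and let $h_T=w*T\phi(T\cdot)$. With $\tau(s)=\int_{|r|\ge s}\phi(r)dr$, we have $\eta\,|w-h_T|(s)\le\tau(T|s|)+\tau(T|s-\eta|)$. If $\tau(s_0)=1/2$, the band-limited function $H=2\phi*\tau((|\cdot|-s_0)_+)$ dominates $\tau(|\cdot|)$. So $H_T(s)=\eta^{-1}\big(H(Ts)+H(T(s-\eta))\big)$ is suitable.
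\\~\\
{\em Proof of Proposition \ref{p:four}.}
Let first $h$ be band-limited. The symbol $b$ in (F2) satisfies $b(-z)=\overline{b(z)}$. In local frames, $P(\K_h)$ is a sum of products of four components with smooth coefficients, and these coefficients can be absorbed in the symbols. Denote also by $P$ the associated symmetric $4$-linear form. Then $P(b,b,\bar b,\bar b)=\frac83\overline P\,|\widehat h(t)|^4$, and Lemma \ref{l:glob} gives, for every $x$,
\[
\frac{\lambda^2}{\log\lambda}\int_MP(\K_h(x,y))\,dy\longrightarrow\frac3{2\pi^2}\int P(b,b,\bar b,\bar b)\,d\varpi=\frac{4\overline P}{\pi^2}\int|\widehat h(t)|^4d\varpi .
\]
By \eqref{e:L46} we may integrate in $x$ by dominated convergence, which gives the limit $\frac{8\overline P}\pi\int|\widehat h|^4d\nu$. The bound $\int|\K_h|^6\le C\lambda^{-2}$ also follows from \eqref{e:L46}. This settles the case of smooth windows.

Now let $w$ be sharp. We apply Lemma \ref{l:maj}, then the above limit for $H_T$ and $P=|\cdot|^4$, and finally Lemma \ref{l:nu}:
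\[
\limsup_{\lambda\to\infty}\frac{\lambda^2}{\log\lambda}\int|\K-\K_{h_T}|^4\le C\int|\widehat H_T|^4d\nu\le CT^{-3},
\]
with $C$ independent of $T$. Since $\int|\widehat h_T|^4d\nu\to I(w)$, H\"older's inequality yields the announced limit. The bound on the sixth moment follows from Lemma \ref{l:maj} and $w\le h_1+H_1$.
\hfill$\Box$
\medskip

We close the section with the behaviour of the covariance on the diagonal. The first item is known, see \cite{CH20} and the references given there.

\begin{lemma}\label{l:diag}
\begin{enumerate}
\item[(i)] If $M$ has no self-focal point, then $\Sigma_x\to{\rm Id}$ uniformly in $x$.
\item[(ii)] If $w$ is smooth and $g$ is bumpy, then $\int_M|\Sigma_x-{\rm Id}|^2dx\le C/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be band-limited and take $y=x$ in (F2). The charts at $t_0=0$ contribute $\frac{\widehat h(0)}{2\pi}\int\bar e_\theta\otimes e_\theta\,d\theta=\widehat h(0)\,{\rm Id}$. Hence, locally in $x$ and up to $O(1/\lambda)$, the difference $\K_h(x,x)-\widehat h(0)\,{\rm Id}$ is a finite sum of integrals
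\begin{equation}\label{e:loop}
\int e^{i\lambda\psi(x,\theta)}a(x,\theta)\,d\theta .
\end{equation}
Here $\psi$ is the restriction to $y=x$ of the phase of a chart which stays away from $t=0$. Thus $\partial_\theta\psi$ vanishes only if $\gamma_\theta(t)=x$ for some $t\ne0$.
\medskip

$(i)$ At a given $x_0$ these directions form a negligible compact set. We remove a neighbourhood of small measure of this set and integrate by parts on the rest, which is possible for all $x$ near $x_0$. By compactness of $M$, \eqref{e:loop} tends to $0$ uniformly. This proves the claim for smooth windows. For sharp ones, it follows from \eqref{e:approx}, since $\pm\big(\Sigma_x-\K_{h_T}(x,x)\big)\le\K_{H_T}(x,x)$ as quadratic forms.
\medskip

$(ii)$ We claim that the differential of $\partial_\theta\psi$ in $(x,\theta)$ does not vanish where $\partial_\theta\psi=0$. Consider such a point, and the corresponding loop $\gamma$ with $\gamma(t)=\gamma(0)$. As a function on $SM\times M$, $\partial_\theta\Phi$ is a defining function of the hypersurface $\{y\in\gamma_\theta\}$. If the differential vanished, $Y(0)-Y(t)$ would thus be parallel to $\dot\gamma(t)$ for every Jacobi field $Y$ which is either $\dot\gamma$ or normal to $\gamma$.

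The choice $Y=\dot\gamma$ gives $\dot\gamma(t)=\pm\dot\gamma(0)$. The minus sign would force $\gamma(t-s)=\gamma(s)$ and $\dot\gamma(t/2)=0$, so $\gamma$ is a closed geodesic. Then $Y(t)=Y(0)$ for all normal Jacobi fields, so the linearized Poincar\'e map minus the identity is not onto. This contradicts bumpiness and proves the claim.

After a partition of unity, one of $\partial_\theta\psi$, $\partial_\theta^2\psi$, $\nabla_x\partial_\theta\psi$ does not vanish on the support of $a$. Integration by parts, stationary phase and \eqref{e:hor1}, respectively, show that \eqref{e:loop} is $O(\lambda^{-1/2})$ in $L^2(dx)$.
\end{proof}

\section{Chaotic decomposition}\label{sec:H}

In this section $M$ has no self-focal point, and $\lambda$ is so large that $|\Sigma_x-{\rm Id}|\le1/2$ for all $x$. The local Weyl bound $\sum_{s\le\lambda_n\le s+1}|\nabla^i\varphi_n(x)|^2\le C_i(1+s)^{1+2i}$, see \cite{Ho68}, gives
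\begin{equation}\label{e:der}
\E|\nabla^if_\lambda(x)|^2\le C_i\lambda^{2i},\quad i\ge0 .
\end{equation}
We write $Z_k(A)$ for the part of $Z_k$ which lies in a Borel set $A$.

\begin{lemma}\label{l:cell}
If $A$ has diameter at most $1/\lambda$, then $\E(Z_k(A)^2)\le C\lambda^{2k-4}$.
\end{lemma}

\begin{proof}
Dilate normal coordinates by $\lambda$, and let $F$ be the resulting $\R^k$-valued field. Its derivatives have bounded variances by \eqref{e:der}, and its $1$-jet is uniformly non-degenerate. Hence there is $r_0>0$ such that, for $r=|y-y'|\le r_0$, the density of $(F(y),F(y'))$ is at most $Cr^{-k}$. Given $F(y)=F(y')=0$, the field is centered Gaussian with a smaller covariance, so its local $C^2$ norm has bounded moments. When $k=2$, Taylor's formula shows moreover that the Jacobians at $y$ and $y'$ are then at most $Cr\|F\|_{C^2}^2$.

The integrand in the second order Rice formula \cite[Chapter 6]{AW} is therefore at most $Cr^{k-2}$, which is integrable. The first moment is bounded as well. We conclude by covering the dilated set with a bounded number of discs of diameter $r_0$.
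\end{proof}

For $\zeta=(\zeta_0,\zeta')$ and $\tilde\zeta$ in $\R\oplus\R^2$, and for the centered Gaussian density $p_\Sigma$ with covariance $\Sigma$, put
\begin{align*}
G^1_\Sigma(\zeta)&=\frac1{\sqrt2}\int_{\R^2}|v|\,p_\Sigma\big((0,v)-\zeta\big)\,dv,\\
G^2_\Sigma(\zeta,\tilde\zeta)&=\frac12\int_{\R^4}|v\wedge\tilde v|\,p_\Sigma\big((0,v)-\zeta\big)\,p_\Sigma\big((0,\tilde v)-\tilde\zeta\big)\,dv\,d\tilde v .
\end{align*}
Let $c_q(\Sigma)=\frac1{q!}\nabla^qG^k_\Sigma(0)$ be the $q$-th Taylor coefficient, seen as a symmetric tensor. It is smooth in $\Sigma$, and it vanishes for odd $q$ because $G_\Sigma^k$ is even. For $|\Sigma-{\rm Id}|\le1/2$, the function $G^k_\Sigma$ is entire and bounded by $Ce^{C|\cdot|^2}$. Cauchy's estimates on a polydisc of radius $\sqrt q$ give a constant $C_0$ such that
\begin{equation}\label{e:cq}
q!\,|c_q(\Sigma)|^2\le C_0^q,\quad q\ge1 .
\end{equation}

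Let $S_x:\ell^2\to E_x$ be the linear map sending $(\xi_n)$ to $Df_\lambda(x)$, so that $S_xS_y^*=\K(x,y)$. When $k=2$, it is understood in the next two lemmas that $S_x$ and $\K$ act diagonally on the two copies. Another form of the following expansion, for hypersurfaces, can be found in \cite{ST25}.

\begin{lemma}\label{l:exp}
The projection $Z_k(A)[q]$ is the multiple Wiener integral of the kernel $\lambda^k\int_A(S_x^*)^{\otimes q}c_q(\Sigma_x)\,dx$. Consequently,
\begin{equation}\label{e:cov}
\Cov\big(Z_k(A)[q],Z_k(B)[q]\big)=q!\,\lambda^{2k}\int_{A\times B}\big\langle c_q(\Sigma_x),\K(x,y)^{\otimes q}c_q(\Sigma_y)\big\rangle\,dx\,dy .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:cell}, $Z_k(A)$ is square integrable. Call $g_q$ its symmetric kernels. Shift the Gaussian coefficients by a finitely supported vector $\beta$. By the Cameron-Martin formula, the expectation of $Z_k(A)$ becomes $\sum_q\langle g_q,\beta^{\otimes q}\rangle$. By the Rice formula for non-centered fields \cite[Chapter 6]{AW}, it also equals $\lambda^k\int_AG^k_{\Sigma_x}(S_x\beta)\,dx$. It suffices to identify the terms of degree $q$ in $\beta$.
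\end{proof}

\begin{lemma}\label{l:I2}
We have
\[
\Var(Z_k[2])\le C\lambda^{2k-2}\Big(\frac1\lambda+\lambda\int_M|\Sigma_x-{\rm Id}|^2dx\Big),\qquad\sum_{q\ge6}\Var(Z_k[q])\le C\lambda^{2k-2}.
\]
\end{lemma}

Before the proof, we compute $c_2({\rm Id})$ and $c_4({\rm Id})$. Let $N,\tilde N$ be independent standard Gaussian vectors in $\R^2$, and put $s=|\zeta'|^2+|\tilde\zeta'|^2$. Up to terms of degree six,
\begin{align*}
\E|N+\zeta'|&=\sqrt{\frac\pi2}\Big(1+\frac{|\zeta'|^2}4-\frac{|\zeta'|^4}{64}\Big),\\
\E|(N+\zeta')\wedge(\tilde N+\tilde\zeta')|&=1+\frac s4-\frac{s^2}{64}+\frac3{16}(\zeta'\wedge\tilde\zeta')^2 .
\end{align*}
The first line is the expansion of the mean of the Rice distribution. The second expectation only depends on the singular values of the matrix $(\zeta',\tilde\zeta')$, hence on $s$ and $(\zeta'\wedge\tilde\zeta')^2$. The coefficients of $s$ and $s^2$ are given by the case $\tilde\zeta'=0$. When the matrix is $r\,{\rm Id}$, the determinant is the difference of two independent Gamma variables with parameters $1+n$ and $1$, where $n$ is Poisson with mean $r^2$. Its absolute value has mean $\E(n+2^{-n})=r^2+e^{-r^2/2}$, which gives the coefficient $3/16$.

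We multiply by the Gaussian factors in $\zeta_0,\tilde\zeta_0$, and set $m_1=\frac1{2\sqrt2}$ and $m_2=\frac1{4\pi}$. As a polynomial, $c_2({\rm Id})$ is the sum over the $k$ copies of
\begin{equation}\label{e:c2}
\frac{m_k}2\Big(\frac{|\zeta'|^2}2-\zeta_0^2\Big).
\end{equation}
Similarly, $c_4({\rm Id})$ equals $m_1\pp(\zeta)$ if $k=1$, and $m_2\big(\pp(\zeta)+\pp(\tilde\zeta)+\qq(\zeta,\tilde\zeta)\big)$ if $k=2$, where
\begin{align*}
\pp&=\frac{\zeta_0^4}8-\frac{\zeta_0^2|\zeta'|^2}8-\frac{|\zeta'|^4}{64},\\
\qq&=\frac{\zeta_0^2\tilde\zeta_0^2}4-\frac{\zeta_0^2|\tilde\zeta'|^2+\tilde\zeta_0^2|\zeta'|^2}8-\frac{|\zeta'|^2|\tilde\zeta'|^2}{32}+\frac3{16}(\zeta'\wedge\tilde\zeta')^2 .
\end{align*}

\begin{proof}[Proof of Lemma \ref{l:I2}]
The variance of $Z_k[2]$ is twice the squared Hilbert-Schmidt norm of $\lambda^k\int S_x^*c_2(\Sigma_x)S_x\,dx$. Write $c_2(\Sigma_x)=c_2({\rm Id})+R_x$, with $|R_x|\le C|\Sigma_x-{\rm Id}|$. By \eqref{e:c2} and Green's formula, the part coming from $c_2({\rm Id})$ is diagonal, with entries
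\[
\pi m_k\,\lambda^{k-1}\,w(\lambda_n-\lambda)\Big(\frac{\lambda_n^2}{\lambda^2}-1\Big).
\]
Its squared norm is $O(\lambda^{2k-3})$ by the Weyl bound; this is Berry's cancellation. Green's formula also shows that the operator $S:\beta\mapsto(S_x\beta)_{x\in M}$ has norm at most $C\lambda^{-1/2}$ from $\ell^2$ to $L^2$. The squared norm of the remaining part is thus at most
\[
\lambda^{2k}\,\|S\|^2\int_M\|R_xS_x\|_{HS}^2\,dx\le C\lambda^{2k-1}\int_M|\Sigma_x-{\rm Id}|^2dx .
\]

For the second bound, split $M$ into cells of diameter at most $1/\lambda$, in such a way that each ball of radius $1/\lambda$ meets a bounded number of them. Call a pair of cells $(A,B)$ {\em singular} if $|\K|>1/(2C_0)$ somewhere on $A\times B$. By \eqref{e:cq}, \eqref{e:cov} and Proposition \ref{p:four}, the other pairs contribute at most
\[
C\lambda^{2k}\int_{M\times M}|\K|^6\le C\lambda^{2k-2}.
\]
By \eqref{e:der}, $|\K|$ is $C\lambda$-Lipschitz. Each singular pair thus provides a ball of $M\times M$, with radius of order $1/\lambda$, on which $|\K|\ge1/(4C_0)$. These balls have bounded overlap, so there are at most $C\lambda^4\int|\K|^6\le C\lambda^2$ singular pairs. By the Cauchy-Schwarz inequality and Lemma \ref{l:cell}, each of them contributes at most $C\lambda^{2k-4}$.
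\end{proof}

\section{Asymptotic variance and examples}\label{sec:var}

\subsection{Surfaces without self-focal points}~\\
{\em Proof of Theorem \ref{TheoVar}.}
The finiteness of $I(w)$ is in Lemma \ref{l:nu}, and item $(ii)$ follows from item $(i)$ together with Lemmas \ref{l:diag} and \ref{l:I2}. By Lemma \ref{l:I2}, item $(i)$ amounts to
\[
\Var(Z_k[4])\sim B_k\,I(w)\,\lambda^{2k-2}\log\lambda .
\]
We know that $\Sigma_x\to{\rm Id}$ uniformly and that $\int|\K|^4\le C\lambda^{-2}\log\lambda$. So we may replace $c_4(\Sigma_x)$ and $c_4(\Sigma_y)$ by $c_4({\rm Id})$ in \eqref{e:cov}, at the cost of an error $o(\lambda^{2k-2}\log\lambda)$.

View $\pp$ as a symmetric $4$-linear form, and $\qq$ as a $4$-linear form which is symmetric in its first two and in its last two arguments. For $c\in\{\pp,\qq\}$, put $P_c(\K)=\langle c,\K^{\otimes4}c\rangle$. Up to the same error,
\[
\Var(Z_1[4])=24\,m_1^2\lambda^2\int P_\pp(\K),\qquad
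\Var(Z_2[4])=m_2^2\lambda^4\int\big(48\,P_\pp(\K)+4\,P_\qq(\K)\big).
\]
Let $e=e_v$. The bilinear form associated with $|\zeta'|^2$ takes the value $-2$ on $(e,e)$ and $2$ on $(e,\bar e)$. The wedge term in $\qq$ vanishes on collinear vectors. Hence, for every $v$,
\[
\pp(e,e,\bar e,\bar e)=\frac18-\frac1{12}-\frac1{16}=-\frac1{48},\qquad\qq(e,\bar e,e,\bar e)=-\frac38,\qquad\qq(e,e,\bar e,\bar e)=\frac58 .
\]
Now $16\,\overline{P_c}$ is the sum of the squares of the values of $c$ on the six arrangements of $(e,e,\bar e,\bar e)$. Therefore
\[
16\,\overline{P_\pp}=\frac6{48^2}=\frac1{384},\qquad16\,\overline{P_\qq}=\frac{4\cdot9+2\cdot25}{64}=\frac{43}{32}.
\]
By Proposition \ref{p:four}, the coefficients of $I(w)\lambda^{2k-2}\log\lambda$ are
\[
\frac{24}8\cdot\frac1{2\pi}\cdot\frac1{384}=\frac1{256\pi}=B_1,\qquad
\frac1{16\pi^2}\cdot\frac1{2\pi}\Big(\frac{48}{384}+\frac{43}8\Big)=\frac{11}{64\pi^3}=B_2 .
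\]
\hfill$\Box$
\\~\\
{\em Proof of Corollary \ref{cor:fail}, items (i) and (ii).}
If there are no conjugate points, then $\nu=\area(M)\,\delta_0$ and $I(w)=\area(M)$.

Conversely, assume that $I(w)=\area(M)$ and that some geodesic has a conjugate time $t_0$. The zeros of $j_\theta$ are simple, so they persist and move continuously when $\theta$ varies in $SM$. Hence all conjugate times belong to the zero set of $\widehat w$, which is discrete. It follows that $\{\theta\in SM:j_\theta(t_0)=0\}$ is open as well as closed, so it is all of $SM$. The map $\theta\mapsto\exp_x(t_0\theta)$ is then constant on each circle $S_xM$. Comparing $\theta$ with $-\theta$, we get $\gamma(s+t_0)=\gamma(s-t_0)$ for every geodesic $\gamma$ and every $s$. All points are then self-focal, a contradiction. Inequality \eqref{e:fail} now follows from Theorem \ref{TheoVar}~$(i)$.

Every metric on the sphere or on the projective plane has conjugate points, since the universal cover is compact. By Hopf's theorem \cite{Hopf}, so does every non-flat metric on the torus or on the Klein bottle. As the absence of self-focal points is a residual property, item $(ii)$ follows.
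\hfill$\Box$

\subsection{Nearly round spheres}
Let $g$ tend to the unit round metric in the $C^\infty$ topology, among metrics without self-focal points. Then $j_\theta(t)$ tends to $\sin t$ in $C^1$ on bounded intervals, uniformly in $\theta$. Lemma \ref{l:nu} controls the large values of $t$, and we obtain
\[
\frac{I(w)}{\area(M)}\longrightarrow\sum_{n\in\Z}|\widehat w(n\pi)|^4 .
\]
For a sharp window of width $\eta\le1$, Poisson's summation formula shows that this sum equals $\frac1\pi\int|\widehat w|^4dt=\frac4{3\eta}$. For Zelditch's window, the lower limits in \eqref{e:fail} thus exceed Berry's values by a factor of at least $4/3-o(1)$. The factor becomes arbitrarily large for narrow windows.

\subsection{A chaotic sphere}
Burns and Gerber \cite{BG89} constructed real analytic metrics on the sphere whose geodesic flow is Bernoulli, and in particular ergodic. Item $(iii)$ of Corollary \ref{cor:fail} follows from item $(i)$ and the next proposition. The idea of its proof, namely that a self-focal point produces a separating invariant surface, comes from Sogge, Toth and Zelditch \cite{STZ}.

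\begin{proposition}
A real analytic metric on the sphere with ergodic geodesic flow has no self-focal point.
\end{proposition}

\begin{proof}
Assume that $x$ is self-focal. The analytic set $\{v\in T_xM:\exp_xv=x\}$ is then uncountable. From each of its non-isolated points starts an analytic arc contained in the set. By the Gauss lemma $|v|$ is constant along this arc, and by analyticity the whole circle belongs to the set. Let $T>0$ be the smallest radius of such a circle. The geodesic flow $G^T$ maps $S_xM$ onto itself, and only countably many directions return to $x$ before time $T$.

The map $\iota$ descends to an immersion in $SM$ of the closed surface obtained from $\Lambda$ by identifying $(t+T,\theta)$ with $(t,G^T\theta)$. Its image $L$ is compact and invariant under the flow. A direction $\theta\in S_xM$ which does not return before time $T$ has only one preimage. Near such a point, $L$ is a single smooth sheet.

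The involution $z\mapsto-z$ also descends to the closed surface. It reverses $\iota$, so it has no fixed point, and it preserves the base point in $M$. The immersed surface therefore meets a generic fibre $S_yM$ an even number of times. This fibre generates $H_1(SM;\Z/2\Z)$, so every closed curve has intersection number zero modulo $2$ with the surface. The two sides of the single sheet must then lie in different components of $SM\setminus L$. These components are open and invariant, which contradicts ergodicity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An82} D. V. Anosov. On generic properties of closed geodesics. {\em Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982).

\bibitem{AW} J.-M. Aza\"{\i}s and M. Wschebor. {\em Level sets and extrema of random processes and fields.} Wiley, 2009.

\bibitem{Be77} M. V. Berry. Focusing and twinkling: critical exponents from catastrophes in non-Gaussian random short waves. {\em J. Phys. A} 10 (1977).

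\bibitem{Be02} M. V. Berry. Statistics of nodal lines and points in chaotic quantum billiards: perimeter corrections, fluctuations, curvature. {\em J. Phys. A} 35 (2002).

\bibitem{BG89} K. Burns and M. Gerber. Real analytic Bernoulli geodesic flows on $S^2$. {\em Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem{CH20} Y. Canzani and B. Hanin. Local universality for zeros and critical points of monochromatic random waves. {\em Comm. Math. Phys.} 378 (2020).

\bibitem{CS72} L. Carleson and P. Sj\"olin. Oscillatory integrals and a multiplier problem for the disc. {\em Studia Math.} 44 (1972).

\bibitem{DEL} F. Dalmao, A. Estrade and J. R. Le\'on. On $3$-dimensional Berry's model. arXiv preprint (2019).

\bibitem{DNPR} G. Dierickx, I. Nourdin, G. Peccati and M. Rossi. Small scale CLTs for the nodal length of monochromatic waves. arXiv:2005.06577.

\bibitem{Du74} J. J. Duistermaat. Oscillatory integrals, Lagrange immersions and unfolding of singularities. {\em Comm. Pure Appl. Math.} 27 (1974).

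\bibitem{DG75} J. J. Duistermaat and V. Guillemin. The spectrum of positive elliptic operators and periodic bicharacteristics. {\em Invent. Math.} 29 (1975).

\bibitem{Hopf} E. Hopf. Closed surfaces without conjugate points. {\em Proc. Nat. Acad. Sci. USA} 34 (1948).

\bibitem{Ho68} L. H\"ormander. The spectral function of an elliptic operator. {\em Acta Math.} 121 (1968).

\bibitem{Ho73} L. H\"ormander. Oscillatory integrals and multipliers on $FL^p$. {\em Ark. Mat.} 11 (1973).

\bibitem{KL01} M. Kratz and J. R. Le\'on. Central limit theorems for level functionals of stationary Gaussian processes and fields. {\em J. Theoret. Probab.} 14 (2001).

\bibitem{MPRW} D. Marinucci, G. Peccati, M. Rossi and I. Wigman. Non-universality of nodal length distribution for arithmetic random waves. {\em Geom. Funct. Anal.} 26 (2016).

\bibitem{NPR} I. Nourdin, G. Peccati and M. Rossi. Nodal statistics of planar random waves. {\em Comm. Math. Phys.} 369 (2019).

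\bibitem{STZ} C. D. Sogge, J. A. Toth and S. Zelditch. About the blowup of quasimodes on Riemannian manifolds. {\em J. Geom. Anal.} 21 (2011).

\bibitem{SZ02} C. D. Sogge and S. Zelditch. Riemannian manifolds with maximal eigenfunction growth. {\em Duke Math. J.} 114 (2002).

\bibitem{ST25} M. Stecconi and A. P. Todino. New chaos decomposition of Gaussian nodal volumes. arXiv:2505.22350.

\bibitem{ST26} M. Stecconi and A. P. Todino. Statistics on Yau's conjecture: variance asymptotics. arXiv:2607.09946.

\bibitem{W10} I. Wigman. Fluctuations of the nodal length of random spherical harmonics. {\em Comm. Math. Phys.} 298 (2010).

\bibitem{W22} I. Wigman. On the nodal structures of random fields: a decade of results. arXiv:2206.10020.

\bibitem{Ze09} S. Zelditch. Real and complex zeros of Riemannian random waves. {\em Contemp. Math.} 484 (2009).

\bibitem{Zw} M. Zworski. {\em Semiclassical analysis.} American Mathematical Society, 2012.

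\end{thebibliography}

\end{document}
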